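\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\numberwithin{equation}{section}

\title[Weighted Hessian and the gap of critical exponents]{On the weighted quaternionic and
octonionic Hessian and the gap of critical exponents of discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E40, 58J50; Secondary 32U05, 53C35.}

\begin{abstract}
By Corlette's gap theorem, a discrete isometry group of infinite covolume has critical exponent
at most $4n$ on the quaternionic hyperbolic $n$-space, $n\geq2$, and at most $16$ on the
octonionic hyperbolic plane. We show that none of these bounds is optimal. In particular, they
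can be lowered to $4n-\frac43+O(\frac1n)$ and $11+\sqrt{21}$. As an application, for
$n\geq14$ a quaternionic hyperbolic manifold of infinite volume with injectivity radius bounded
below has the homotopy type of a complex of dimension at most $4n-4$, and this is sharp. The main
tool is the invariant Hessian behind the weighted transformation formula of plurisubharmonic
functions. Integration by parts for this Hessian recovers Corlette's constants. The gain comes
from a second, nonlinear formula attached to the line spanned by the gradient of a ground state.
\end{abstract}
\keywords{critical exponent; Corlette's gap theorem; bottom of the spectrum; quaternionic and
octonionic Hessian; cohomological dimension}
\maketitle

\section{Introduction}

Kostant \cite{Ko} determined the spherical unitary representations of ${\rm Sp}(n,1)$, $n\geq2$,
and ${\rm F}_{4(-20)}$, and found the trivial one to be isolated. Corlette \cite{Co90} deduced
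a gap for the critical exponents of discrete subgroups, and so for the Hausdorff dimensions of
their conical limit sets (cf.\ also \cite{CI}). Leuzinger \cite{Le} extended the gap to other
semisimple groups with property (T), and Connell-Farb-McReynolds \cite{CFM} used it to prove
vanishing theorems for homology. As far as we know, Corlette's constants have never been
improved, and whether they are optimal has been open. They are the endpoints of the
complementary series, so unitarity alone cannot lower them.

In another direction, Alesker \cite{A03,A08} introduced plurisubharmonic functions of
quaternionic and octonionic variables. Recently, Wang \cite{W26} discovered that an octonionic
plurisubharmonic function, composed with an automorphism of the unit ball, becomes
plurisubharmonic again after multiplication by a weight $|\Psi_{\mathbf a}|^{-6}$. His proof is a
Kelvin transform on each octonionic line. He also established a formula of integration by parts
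for the mixed Monge-Amp\`ere operator. For the quaternionic weight, whose exponent is $2$, see
\cite{A12,W22}. The exponents $6$ and $2$ are exactly the widths of Corlette's gaps. We use this
observation to show that the gaps are in fact wider.

Let $\mathbb F=\mathbb H$ and $n\geq2$, or $\mathbb F=\mathbb O$ and $n=2$. Put
\[
 d=\dim_{\mathbb R}\mathbb F,\qquad N=dn,\qquad h=N+d-2 .
\]
Denote by $X$ the hyperbolic $n$-space over $\mathbb F$, with sectional curvature in $[-4,-1]$.
Its volume entropy is $h$, which equals $4n+2$ or $22$. Throughout, $\Gamma$ is a torsion-free
discrete group of isometries of $X$, and $M=\Gamma\backslash X$. The {\it critical exponent}
$\delta$ is the infimum of $s>0$ such that $\sum_{g\in\Gamma}e^{-s\dist(o,go)}<\infty$, where
$o\in X$. It determines the {\it bottom of the spectrum} $\lambda_0(M)$ of $-\Delta$ by
\begin{equation}\label{eq:EPS}
 \lambda_0(M)=\delta(h-\delta)\quad{\rm if}\ \delta\geq h/2,\qquad
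 \lambda_0(M)=h^2/4\quad{\rm otherwise}
\end{equation}
(cf.\ \cite[Section 4]{Co90}).

\vskip 2mm
{\bf Theorem A} \cite[Section 4]{Co90} {\it If $M$ has infinite volume, then $\delta\leq4n$ for
$\mathbb F=\mathbb H$ and $\delta\leq16$ for $\mathbb F=\mathbb O$. Equivalently,
$\lambda_0(M)\geq(d-2)N$, which is $8n$ and $96$, respectively.}
\vskip 2mm

Our main result improves Theorem A in every case. No finiteness condition on $\Gamma$ is needed.

\begin{thm}\label{thm:gap}
If $M$ has infinite volume, then $\lambda_0(M)\geq\Lambda$ and
$\delta\leq\frac h2+\sqrt{\frac{h^2}4-\Lambda}$, where
\[
 \Lambda=\left\{\begin{array}{ll}
 100,&\mathbb F=\mathbb O,\\[1mm]
 16+\varepsilon_0,&\mathbb F=\mathbb H,\ n=2,\\[1mm]
 (n+2)^2,&\mathbb F=\mathbb H,\ n=3,4,5,\\[1mm]
 \dfrac{40n(n^2-5n+1)}{(3n-2)(n-4)},\quad&\mathbb F=\mathbb H,\ n\geq6,
 \end{array}\right.
\]
and $\varepsilon_0>0$ is an absolute constant. In each case $\Lambda>(d-2)N$.
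\end{thm}

Thus $\delta\leq11+\sqrt{21}<15.59$ for $\mathbb O$, and $\delta\leq4n-\frac43+O(\frac1n)$ for
$\mathbb H$. Lattices of a totally geodesic hyperplane have $\delta=14$ and $\delta=4n-2$,
respectively. We do not determine the best constants, and our proof gives no value for
$\varepsilon_0$.

For $\Gamma$ of infinite covolume without parabolic elements, it is shown in \cite{CFM} that the
homological dimension is at most $4n-2$ for $\mathbb H$ and at most $12$ for $\mathbb O$. The
lattices just mentioned have dimension $4n-4$ and $8$. For large $n$, Theorem \ref{thm:gap}
removes the two remaining quaternionic degrees, under a stronger hypothesis than that of
\cite{CFM}.

\begin{thm}\label{thm:dim}
Suppose that $M$ has infinite volume and its injectivity radius has a positive lower bound. Then
$M$ is homotopy equivalent to a CW complex of dimension at most $4n-4$ if $\mathbb F=\mathbb H$
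and $n\geq14$, and at most $11$ if $\mathbb F=\mathbb O$.
\end{thm}

The bound $4n-4$ is sharp. The theorem applies to convex cocompact groups which are not lattices,
and to all subgroups of infinite index in torsion-free cocompact lattices. So for $n\geq14$, no
subgroup of such a lattice has cohomological dimension $4n-3$, $4n-2$ or $4n-1$.

Let us describe the method. For a tangent vector $\xi\neq0$, let $P_\xi$ be the orthogonal
projection onto the $\mathbb F$-line $\ell(\xi)$ containing $\xi$. Let $\Pi$ be the linear map on
symmetric operators with $\Pi(\xi\otimes\xi)=|\xi|^2P_\xi$. The {\it weighted Hessian} of a
function $u$ is
\begin{equation}\label{eq:H}
 \mathcal Hu:=\Pi(\nabla^2u)+d(d-2)\,u\,I .
\end{equation}
It is the invariant counterpart of Wang's formula (cf.\ Remark \ref{rem:weight}), and it descends
to $M$. Integration by parts for $\mathcal H$ gives the constant $(d-2)N$, with equality only if
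a ground state $u$ has $\mathcal Hu=0$ in the mean. A positive function with $\mathcal Hu=0$ is an
eigenfunction on each totally geodesic line, and this bounds $|\nabla\log u|^2$ by $d^2$. But the
mean of $|\nabla\log u|^2$ is $\lambda_0$, and $(d-2)N>d^2$ unless $(d,n)=(4,2)$. The following
divergence formula makes this conflict quantitative.

\begin{lem}\label{lem:line}
Let $f$ be a smooth function on an open subset of $X$ with $v:=\nabla f\neq0$. Put $e=v/|v|$,
$A=\nabla^2f$, $P=P_v$ and
\begin{equation}\label{eq:notation}
 \alpha=-\langle Ae,e\rangle,\quad \beta=-\tr(PA),\quad y=(I-P)Ae,\quad w=(I-P)\Pi(A)e .
\end{equation}
Then the vector field $Z:=PAv+\beta v$ satisfies
\begin{equation}\label{eq:line}
 \dv Z=(\beta-\alpha)\Delta f+|AP|^2-\alpha\beta+2|y|^2-3\langle y,w\rangle-4(d-1)|v|^2 .
\end{equation}
\end{lem}

This is a divergence form of the computation behind the gradient estimate of Cheng-Yau \cite{CY},
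carried out along the variable line $\ell(v)$. The linear identity for $\mathcal H$ is of the same
nature as Corlette's Bochner formula \cite{Co92}. Bounding the dimension of $\Gamma$ by its critical
exponent goes back to Kapovich \cite{Ka}, who used the method of Besson-Courtois-Gallot \cite{BCG}.
Morse theory was applied to this problem by Connell-McReynolds-Wang \cite{CMW}.

Section 2 contains the linear algebra and the closedness of the weighted Hessian. In Section 3, we
prove Lemma \ref{lem:line} and obtain integral relations for a ground state. They give the explicit
constants of Theorem \ref{thm:gap} in Section 4, while the quaternionic plane is treated in Section
5. Theorem \ref{thm:dim} is proved in Section 6. In the appendix, we compute the ground state of a
hyperplane, for which the integral relations are equalities.

\section{Linear algebra and the weighted Hessian}

\subsection{The Hermitian part of a symmetric operator}
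We identify a tangent space of $X$ with $\mathbb F^n=\mathbb R^N$. The isotropy group $K$ is
${\rm Sp}(n){\rm Sp}(1)$ or ${\rm Spin}(9)$. It permutes the right $\mathbb F$-lines and is
transitive on the unit sphere. Traces, inner products and norms of operators are the real ones,
with $\langle A,B\rangle=\tr(A^tB)$. Write $\xi\cdot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$.

A Hermitian matrix over $\mathbb F$ acts on $\mathbb F^n$ as a real symmetric operator, which we
also call {\it Hermitian}. It can be diagonalized by $K$ (cf.\ \cite{A03} and
\cite[Proposition 7.1]{AG}), so it has the form $\sum_{i=1}^nt_iP_{e_i}$ with mutually orthogonal
lines $\ell(e_i)$. The matrix $\xi\xi^*$ acts as $|\xi|^2P_\xi$ and is quadratic in $\xi$.
Therefore $\Pi$ is well defined, commutes with $K$, and takes Hermitian values. For $\mathbb O$ it
is the map $\mathcal T$ of \cite{AG,W26}.

\begin{lem}\label{lem:algebra}
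Let $A$ be symmetric, $H$ Hermitian and $e$ a unit vector.
\\
(1) $\Pi$ is self-adjoint, $\langle\Pi(A)e,e\rangle=\tr(P_eA)$, $\tr\Pi(A)=d\tr A$, and
$\Pi(H)=dH$.
\\
(2) $He=te+w$ with $t\in\mathbb R$ and $w\perp\ell(e)$. If $\tr H=0$, then
\[
 \frac1d|H|^2\geq\frac n{n-1}t^2+2|w|^2 .
\]
(3) For an orthonormal basis $\{\epsilon_i\}$ of $\mathbb R^N$ and any vector $\eta$,
\[
 2\sum_i\Pi(A\epsilon_i\cdot\eta)\epsilon_i=(\tr A)\eta+2A\eta-\Pi(A)\eta .
\]
\end{lem}

\begin{proof}
(1) Real parts of triple products in $\mathbb O$ are associative and cyclically invariant. Hence
\[
 \langle\Pi(\xi\otimes\xi),\eta\otimes\eta\rangle
 =\sum_{i,j}{\rm Re}\big((\xi_i\overline\xi_j)(\eta_j\overline\eta_i)\big),
\]
which is symmetric in $\xi$ and $\eta$. This gives the first two claims. The others follow from
$\tr P_\xi=d$ and $\Pi(P_\xi)=dP_\xi$.

(2) By the action of $K$, we may take $e=(1,0,\dots,0)$. If $H=(h_{ij})$, then $t=h_{11}$,
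$|w|^2=\sum_{i>1}|h_{i1}|^2$ and $|H|^2=d\sum|h_{ij}|^2$. When $\tr H=0$, we have
$\sum_{i>1}h_{ii}^2\geq t^2/(n-1)$.

(3) Differentiate the identity
\begin{equation}\label{eq:symbol}
 \Pi(\xi\otimes\xi)\xi=|\xi|^2\xi
\end{equation}
in the direction $\eta$ to get
$2\Pi(\xi\cdot\eta)\xi=|\xi|^2\eta+2\langle\xi,\eta\rangle\xi-\Pi(\xi\otimes\xi)\eta$.
This is the claim for $A=\xi\otimes\xi$, and both sides of the claim are linear in $A$.
\end{proof}

\subsection{The weighted Hessian and its closedness}
Since $\Pi$ commutes with $K$, it is a parallel tensor on $X$ and on $M$. For a unit vector $e$,
the Jacobi operator $R(\cdot,e)e$ equals $-4$ on $\ell(e)\cap e^\perp$ and $-1$ on
$\ell(e)^\perp$.

\begin{lem}\label{lem:cosh}
Let $r=\dist(\cdot,p)$ for a point $p\in X$, and put $\xi=\nabla\log\cosh r$ and
$\phi=\cosh^{-s}r$. Then $|\xi|<1$ and
\begin{equation}\label{eq:cosh}
 \nabla^2\phi=s\phi\big[(s+2)\,\xi\otimes\xi-I-\Pi(\xi\otimes\xi)\big].
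\end{equation}
In particular, $\mathcal H\phi=0$ for $s=d-2$.
\end{lem}

\begin{proof}
We have $|\xi|=\tanh r$. The Hessian of $r$ equals $2\coth2r$ on $\ell(\xi)\cap\xi^\perp$ and
$\coth r$ on $\ell(\xi)^\perp$. So
$\nabla^2\log\cosh r=I+\Pi(\xi\otimes\xi)-2\,\xi\otimes\xi$, which gives \eqref{eq:cosh}. By Lemma
\ref{lem:algebra} (1), $\Pi(\nabla^2\phi)=s\phi[(s+2-d)\Pi(\xi\otimes\xi)-dI]$.
\end{proof}

\begin{rem}\label{rem:weight}
In the octonionic ball, $1-|\mathbf x|^2=\cosh^{-2}\dist(\mathbf x,\mathbf 0)$. The weight
$|\Psi_{\mathbf a}|^{-6}$ attached in \cite{W26} to an automorphism $T_{\mathbf a}$ is a constant
multiple of $(1-|T_{\mathbf a}\mathbf x|^2)^3/(1-|\mathbf x|^2)^3$. So Wang's formula says that
plurisubharmonic functions multiplied by $\cosh^{-6}\dist(\cdot,\mathbf 0)$ form an invariant
class. The constant in \eqref{eq:H} is the one for which $\mathcal H$ annihilates this factor.
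\end{rem}

With this weight, $\mathcal Hu$ is closed in the same sense as a flat Hessian, with no curvature
term.

\begin{prop}\label{prop:closed}
For a smooth function $u$, we have
\[
 \dv\mathcal Hu=\frac1d\nabla\tr\mathcal Hu=\nabla\big(\Delta u+(d-2)Nu\big).
\]
\end{prop}

\begin{proof}
The second equality follows from Lemma \ref{lem:algebra} (1). The vector field
$Du:=\dv\mathcal Hu-\frac1d\nabla\tr\mathcal Hu$ is linear in $\nabla^3u$ and $\nabla u$. By
\eqref{eq:symbol}, the totally symmetric part of $\nabla^3u$ does not contribute to it. The rest of
$\nabla^3u$ is linear in $\nabla u$ by the Ricci identity. Thus $Du=L\nabla u$ for a field of
endomorphisms $L$ independent of $u$. By Lemma \ref{lem:cosh}, $Du=0$ for
$u=\cosh^{2-d}\dist(\cdot,p)$. As $p$ varies, the gradients of these functions at a fixed point
span the tangent space. So $L=0$.
\end{proof}

\section{Integration by parts}

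\subsection{The divergence formula along the gradient line}

\begin{proof}[Proof of Lemma \ref{lem:line}]
Put $\rho=|v|^2$ and $Q=\Pi(v\otimes v)=\rho P$. Then $\rho Z=QAv-\langle Q,A\rangle v$, and
$\nabla_\xi Q=2\Pi(A\xi\cdot v)$. By Lemma \ref{lem:algebra} (3) and (1), respectively,
\begin{align*}
 \dv(QAv)&=\big\langle Av,(\tr A)v+2Av-\Pi(A)v\big\rangle+\tr(QA^2)
   +\sum_i\langle(\nabla_{\epsilon_i}A)v,Q\epsilon_i\rangle,\\
 \dv(\langle Q,A\rangle v)&=2\langle\Pi(A)v,Av\rangle+\langle Q,A\rangle\tr A
   +\langle Q,\nabla_vA\rangle .
\end{align*}
At a given point, choose the basis so that $\epsilon_1,\dots,\epsilon_d$ span $\ell(v)$. By the
Ricci identity, the difference of the two terms with third derivatives is
\[
 \rho\sum_{i=1}^d\big\langle(\nabla_{\epsilon_i}A)v-(\nabla_vA)\epsilon_i,\epsilon_i\big\rangle
 =\rho\sum_{i=1}^d\langle R(\epsilon_i,v)v,\epsilon_i\rangle=-4(d-1)\rho^2 .
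\]
Consequently,
\[
 \frac1\rho\dv(\rho Z)=(\beta-\alpha)\Delta f+2|Ae|^2-3\langle\Pi(A)e,Ae\rangle+|AP|^2-4(d-1)\rho .
\]
To get $\dv Z$, we subtract
\[
 \frac1\rho\langle\nabla\rho,Z\rangle=\frac2\rho\langle Av,Z\rangle=2|PAe|^2-2\alpha\beta .
\]
Now $|Ae|^2-|PAe|^2=|y|^2$. Moreover, $\Pi(A)e=-\beta e+w$ by Lemma \ref{lem:algebra} (1)-(2), so
$\langle\Pi(A)e,Ae\rangle=\alpha\beta+\langle y,w\rangle$. The formula \eqref{eq:line} follows.
\end{proof}

\subsection{Means with respect to a ground state}\label{sec:means}
Suppose that $M$ has infinite volume, and write $\lambda=\lambda_0(M)$. By Theorem A and
\eqref{eq:EPS}, $0<\lambda\leq h^2/4$. On a noncompact complete manifold there is a positive
function $u$ with $\Delta u=-\lambda u$ \cite[Theorem 2.1]{Su}. It need not be square integrable.
We use the notation of Lemma \ref{lem:line} for $f=\log u$, and put $\rho=|v|^2$. Then
\begin{equation}\label{eq:trace}
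 \tr A=\Delta f=-\lambda-\rho .
\end{equation}
The Harnack inequality and Schauder estimates on unit balls of $X$ show that $v$, $A$ and
$\nabla A$ are bounded by a constant depending only on $X$. Since $u$ is real analytic and
nonconstant, the set $\{v=0\}$ has measure zero. So the quantities \eqref{eq:notation} are defined
almost everywhere and are bounded.

For $\eta\in C_c^\infty(M)$, we have
$\int(|\nabla(\eta u)|^2-\lambda\eta^2u^2)=\int u^2|\nabla\eta|^2$. By the definition of
$\lambda_0$, there are $\eta_j\in C_c^\infty(M)$ such that
\begin{equation}\label{eq:eta}
 \int_M\eta_j^2u^2=1,\qquad\int_Mu^2|\nabla\eta_j|^2\rightarrow0 .
\end{equation}
Fix a nonprincipal ultrafilter on $\mathbb N$. Define the {\it mean} $\E[F]$ of a bounded
measurable function $F$ as the limit of $\int F\eta_j^2u^2$ along it. Then $\E$ is linear and
positive, and $\E[1]=1$.

\begin{lem}\label{lem:parts}
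If $Y$ is a smooth bounded vector field on $M$ with bounded divergence, or if $Y=Z$, then
\begin{equation}\label{eq:parts}
 \E\big[\dv Y+2\langle v,Y\rangle\big]=0 .
\end{equation}
\end{lem}

\begin{proof}
For smooth $Y$ and each $j$,
\begin{equation}\label{eq:parts-j}
 \int\big(\dv Y+2\langle v,Y\rangle\big)\eta_j^2u^2=-2\int\eta_ju^2\langle\nabla\eta_j,Y\rangle .
\end{equation}
The right side tends to $0$ by \eqref{eq:eta} and the Cauchy-Schwarz inequality. The field $Z$ is
bounded, and so is $\dv Z$ by \eqref{eq:line}. For $\varepsilon>0$, the field
$Z_\varepsilon=\rho Z/(\rho+\varepsilon)$ is smooth on $M$, and
\[
 \dv Z_\varepsilon=\frac\rho{\rho+\varepsilon}\dv Z
 +\frac{2\varepsilon}{(\rho+\varepsilon)^2}\langle Av,Z\rangle .
\]
Since $|\langle Av,Z\rangle|\leq C\rho$, the last term tends to $0$ boundedly almost everywhere as
$\varepsilon\to0$. Hence \eqref{eq:parts-j} also holds for $Z$.
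\end{proof}

Put $\mu=\lambda-(d-2)N$. The trace-free part of $\mathcal Hu/u$ is
\begin{equation}\label{eq:H0}
 H:=\frac{\mathcal Hu}u+\frac\mu nI=\Pi(A+v\otimes v)+\frac\lambda nI .
\end{equation}
We also introduce
\[
 \gamma:=\beta-\alpha,\qquad z:=\alpha+\lambda-\rho,\qquad
 \lambda':=\frac{n+1}n\lambda,\qquad k:=\frac1{d-1} .
\]

\begin{prop}\label{prop:means}
We have $\E[\rho]=\lambda$, $\E[z]=\E[\alpha]$, and
\begin{gather}
 \E[z^2]=\E[\alpha^2]+2\lambda\E[z],\label{eq:V}\\
 \E\Big[\frac n{n-1}(\gamma+z-\lambda')^2+2|w|^2\Big]\leq\frac1d\E\big[|H|^2\big]
   =\frac{n-1}n\lambda\mu,\label{eq:C}\\
 \E\Big[k\gamma^2-\gamma z-\frac34|w|^2\Big]\leq4(d-1)\lambda .\label{eq:L}
\end{gather}
\end{prop}

\begin{proof}
Take $Y=v$ and $Y=\rho v$ in \eqref{eq:parts}. By \eqref{eq:trace}, we get
\[
 \E[\rho]=\lambda,\qquad \E[\rho^2-2\alpha\rho]=\lambda^2 .
\]
The first identity gives $\E[z]=\E[\alpha]$. Expanding $z^2$ and using both gives \eqref{eq:V}.

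Next, $\dv\mathcal Hu=-\mu\nabla u$ by Proposition \ref{prop:closed}. So
$\dv(uH)=-\frac{n-1}n\mu\nabla u$. As $H$ is Hermitian and trace-free, Lemma \ref{lem:algebra} (1)
gives $\langle H,\nabla^2u\rangle=\frac1d\langle H,\Pi(\nabla^2u)\rangle=\frac ud|H|^2$. Therefore
\[
 u^{-2}\dv(u^2Hv)=\frac1d|H|^2-\frac{n-1}n\mu\rho .
\]
The equality in \eqref{eq:C} is now \eqref{eq:parts} for $Y=Hv$. By \eqref{eq:H0},
\begin{equation}\label{eq:He}
 He=\Big(\rho-\beta+\frac\lambda n\Big)e+w=(\lambda'-\gamma-z)e+w ,
\end{equation}
and the inequality in \eqref{eq:C} follows from Lemma \ref{lem:algebra} (2).

Finally, the trace of $A$ on the $(d-1)$-dimensional space $\ell(v)\cap v^\perp$ is $-\gamma$. Thus
\begin{equation}\label{eq:CS}
 |AP|^2\geq|Ae|^2+k\gamma^2\geq\alpha^2+|y|^2+k\gamma^2 .
\end{equation}
Also $\langle v,Z\rangle=\rho\gamma$. Inserting these and \eqref{eq:trace} in \eqref{eq:line}, we
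find that
\[
 \dv Z+2\langle v,Z\rangle\geq k\gamma^2-\gamma z+3|y|^2-3\langle y,w\rangle-4(d-1)\rho .
\]
Since $3|y|^2-3\langle y,w\rangle\geq-\frac34|w|^2$, taking means gives \eqref{eq:L}.
\end{proof}

The equality in \eqref{eq:C} already shows that $\mu\geq0$, which is Corlette's bound.

\section{The improved gap}

\begin{prop}\label{prop:omega}
Let $0<\omega\leq\frac{8(n-1)}{3n}$, and put
\[
 p=1+k-\frac\omega4,\qquad q=\max\Big\{0,\ n\Big(\frac\omega2-1\Big)+2k+1\Big\}.
\]
If $M$ has infinite volume, then $\lambda=\lambda_0(M)$ satisfies
\begin{equation}\label{eq:main}
 \begin{split}
 &\Big\{(n-1)^2-\frac\omega{1+k\omega}\Big[k(n+1)^2-\frac{q^2}{4p}\Big]\Big\}\lambda\\
 &\hskip 3cm\geq(d-2)N(n-1)^2-4(d-1)\omega n^2 .
 \end{split}
\end{equation}
\end{prop}

\begin{proof}
Add $\frac{n-1}n$ times \eqref{eq:C} to $\omega$ times \eqref{eq:L}. The coefficient of $|w|^2$ is
nonnegative by the assumption on $\omega$. So
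\begin{equation}\label{eq:sum}
 \E[G]\leq\frac{(n-1)^2}{n^2}\lambda\mu+4(d-1)\omega\lambda,
\end{equation}
where
\[
 \begin{split}
 G&:=(\gamma+z-\lambda')^2+\omega(k\gamma^2-\gamma z)\\
  &\phantom{:}=(1+k\omega)\gamma^2-\big(2\lambda'+(\omega-2)z\big)\gamma+(z-\lambda')^2 .
 \end{split}
\]
Minimizing over $\gamma$ at each point, we get
\begin{equation}\label{eq:G}
 G\geq\frac\omega{1+k\omega}\big[k\lambda'^2+pz^2-(2k+1)\lambda'z\big].
\end{equation}
Note that $p>0$. Write $\overline z=\E[z]$. We claim that
\begin{equation}\label{eq:claim}
 p\,\E[z^2]-(2k+1)\lambda'\,\overline z\geq-\frac{q^2\lambda^2}{4pn^2}.
\end{equation}
If $\overline z\leq0$, the left side is nonnegative. Suppose that $\overline z>0$. Since
$\E[\alpha^2]\geq\E[\alpha]^2=\overline z^2$, \eqref{eq:V} gives
$\E[z^2]\geq\overline z^2+2\lambda\overline z$. Moreover,
\[
 (2k+1)\lambda'-2p\lambda=\frac\lambda n\Big(n\Big(\frac\omega2-1\Big)+2k+1\Big)\leq\frac{q\lambda}n .
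\]
So the left side of \eqref{eq:claim} is at least $p\overline z^2-q\lambda\overline z/n$, and the
claim follows. Substitute \eqref{eq:G} and \eqref{eq:claim} in \eqref{eq:sum}, and multiply by
$n^2/\lambda$, to obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap} for $(d,n)\neq(4,2)$]
We apply Proposition \ref{prop:omega} with the following admissible values of $\omega$.
\[
 \renewcommand{\arraystretch}{1.5}
 \begin{array}{c|c|c|c}
 (d,n)&\omega&q&\text{inequality \eqref{eq:main}}\\ \hline
 (8,2)&1/2&0&\frac25\lambda\geq40\\
 (4,3)&1/3&0&\frac{12}5\lambda\geq60\\
 (4,4)&3/4&0&4\lambda\geq144\\
 (4,5)&6/5&0&\frac{40}7\lambda\geq280\\
 (4,n),\ n\geq6&2&5/3&\frac15(3n-2)(n-4)\lambda\geq8n(n^2-5n+1)
 \end{array}
\]
In the last row, $p=5/6$ and $q^2/(4p)=5/6$. Each row gives $\lambda\geq\Lambda$, and the bound for
$\delta$ follows from \eqref{eq:EPS}. For $n\geq6$, the inequality $\Lambda>8n$ is equivalent to
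$2n^2-11n-3>0$, which holds. In the other rows $\Lambda>(d-2)N$ is clear.
\end{proof}

\begin{rem}
These values of $\omega$ are not always the best ones. For example, $\omega=12/5$ gives
$\delta\leq4n-1.48$ for all large $n$.
\end{rem}

\section{The quaternionic hyperbolic plane}

In this section $(d,n)=(4,2)$. Proposition \ref{prop:omega} gives no gain here, so we study the
case of equality. A real hypersurface with unit normal $e$ is {\it curvature-adapted} if its shape
operator preserves $\ell(e)^\perp$. We use the classification of Berndt \cite{Be}: {\it a connected
curvature-adapted real hypersurface with constant principal curvatures in the quaternionic
hyperbolic $n$-space, $n\geq2$, is an open part of a horosphere, of a tube around a totally
geodesic quaternionic hyperbolic subspace (possibly a point), or of a tube around a totally
geodesic complex hyperbolic $n$-space.} All of these bound convex sets. So their principal
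curvatures cannot have both signs.

\begin{prop}\label{prop:rigid}
There is no positive function $u$ on $X$ such that $\Delta u=-16u$, $\rho\equiv16$ and
$H\equiv0$, where $H$ is given by \eqref{eq:H0}.
\end{prop}

\begin{proof}
Suppose that $u$ exists. Then $Av=\frac12\nabla\rho=0$, so $\alpha=0$ and $y=0$. By \eqref{eq:He},
$\beta=\gamma=24$. Hence $Z=24v$ and $\dv Z=24\Delta f$, and \eqref{eq:line} gives
$|AP|^2=192=\gamma^2/3$. This is the case of equality in \eqref{eq:CS}, so $A=-8$ on
$\ell(v)\cap v^\perp$. In particular, $A$ preserves $\ell(v)^\perp$.

The function $b=-f/4$ satisfies $|\nabla b|=1$ and $\Delta b=8$. Its Hessian equals $2$ on
$\ell(v)\cap v^\perp$. So its eigenvalues $\kappa_1,\dots,\kappa_4$ on $\ell(v)^\perp$ have sum
$2$. The integral curves of $\nabla b$ are complete geodesics, along which $\ell(v)^\perp$ is
parallel. The Riccati equation gives $\kappa_i'=1-\kappa_i^2$ on all of $\mathbb R$, and so
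$|\kappa_i|\leq1$. Since $\sum\kappa_i$ is constant, $\sum(1-\kappa_i^2)=0$. Therefore the
$\kappa_i$ are $1,1,1,-1$ everywhere. A level set of $b$ is thus curvature-adapted, with constant
principal curvatures of both signs. This contradicts Berndt's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap} for $(d,n)=(4,2)$]
Suppose that there is a sequence of quotients $M$ of infinite volume with
$\lambda=\lambda_0(M)\to16$. We apply Subsection \ref{sec:means} to each of them and omit the
index. All quantities there are bounded uniformly along the sequence.

By \eqref{eq:C}, the means of $|H|^2$, $|w|^2$ and $(\gamma+z-24)^2$ tend to $0$. So we may replace
$\gamma$ by $24-z$ in \eqref{eq:L}, up to an error $o(1)$. This gives
$\frac43\E[z^2]-40\E[z]\leq o(1)$. By \eqref{eq:V}, $32\E[z]=\E[z^2]-\E[\alpha^2]+o(1)$. Hence
\[
 \frac1{12}\E[z^2]+\frac54\E[\alpha^2]\leq o(1).
\]
Since $\rho-\lambda=\alpha-z$, the smooth function $D:=|H|^2+(\rho-\lambda)^2$ has mean tending to
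$0$. On each $M$ we can therefore choose $\eta$ among the $\eta_j$ in \eqref{eq:eta} so that
\begin{equation}\label{eq:small}
 \int_M\big(D\eta^2u^2+u^2|\nabla\eta|^2\big)\rightarrow0 .
\end{equation}

For a unit tangent vector $\theta$, let $c_\theta$ be the geodesic with initial velocity $\theta$.
Let $\overline D(x)$ be the average of $D(c_\theta(t))$ over $\theta\in S_xM$ and $t\in[0,1]$. As
$|v|\leq C$, for $0\leq t\leq1$ we have
\[
 |\eta u|(c_\theta(-t))\leq C|\eta u|(c_\theta(0))+C\int_0^1(u|\nabla\eta|)(c_\theta(-s))\,ds .
\]
The geodesic flow preserves the Liouville measure $d\theta$ on $SM$, normalized so that the fibres
have mass $1$. Since $D$ is bounded, it follows that
\[
 \begin{split}
 \int_M\overline D\eta^2u^2&=\int_0^1\!\!\int_{SM}D(c_\theta(0))\,(\eta u)^2(c_\theta(-t))\,d\theta\,dt\\
 &\leq C\int_M\big(D\eta^2u^2+u^2|\nabla\eta|^2\big).
 \end{split}
\]
By \eqref{eq:small}, there are points $x\in M$ with $\overline D(x)\to0$. Lift $u$ to $X$, move a
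lift of $x$ to $o$ by an isometry, and normalize $u(o)=1$. A subsequence converges in
$C^\infty_{loc}(X)$ to a positive solution of $\Delta u=-16u$. For this limit, $D=0$ on the unit
ball around $o$, and so on $X$ by real analyticity. This contradicts Proposition \ref{prop:rigid}.
\end{proof}

\section{Poincar\'e series and the dimension of discrete groups}

\begin{prop}\label{prop:Morse}
Suppose that the injectivity radius of $M$ has a positive lower bound, and let
$s>\max\{\delta,h/2\}$. Then $M$ is homotopy equivalent to a CW complex of dimension at most
$\frac n{n+1}(s+2)$.
\end{prop}

\begin{proof}
Let $\phi_p=\cosh^{-s}\dist(\cdot,p)$. Each covariant derivative of $\phi_p$ is bounded by a
constant times $\phi_p$. Hence the Poincar\'e series $U=\sum_{g\in\Gamma}\phi_{go}$ is a smooth
positive function on $M$, and $|\nabla\log U|\leq s$.

We first show that $U\to0$ at infinity. Let $L=\dist(o,p)$, and let $t$ be the distance from $x$ to
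the segment $[o,p]$. Since $X$ is Gromov hyperbolic, $\dist(x,o)+\dist(x,p)\geq L+2t-C$. The
$t$-neighborhood of the segment has volume at most $C(1+L)e^{ht}$. As $2s>h$, we get
$\int_X\phi_o\phi_p\leq C(1+L)e^{-sL}$. Then, as $s>\delta$,
\[
 \int_MU^2=\sum_{g\in\Gamma}\int_X\phi_o\phi_{go}<\infty .
\]
By the bounds for $\nabla\log U$ and the injectivity radius, $U(x)^2\leq C\int_{B(x,1)}U^2$, where
the ball is taken in $M$. The right side tends to $0$ as $x\to\infty$.

By Lemma \ref{lem:cosh}, at each point
\[
 \nabla^2U=sU\big[(s+2)S-B\big],\qquad B:=I+\Pi(S),
\]
where $S$ is a weighted average of operators $\xi\otimes\xi$ with $|\xi|<1$. So $S\geq0$ and
$\tr S\leq1$. Write $\Pi(S)=\sum_{i=1}^nt_iP_{e_i}$ with orthogonal lines. By Lemma
\ref{lem:algebra} (1), $t_i=\tr(P_{e_i}S)\geq0$, and $\sum t_i\leq1$. Suppose that $\nabla^2U\geq0$
on a subspace of dimension $m$. Take a basis of this subspace which is orthonormal for $B$, and
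extend it to such a basis of the tangent space. Evaluating $S$ on this basis gives
\[
 m\leq(s+2)\tr(B^{-1}S)=(s+2)\sum_{i=1}^n\frac{t_i}{1+t_i}\leq\frac n{n+1}(s+2),
\]
where the last step uses the concavity of $t/(1+t)$.

Let $m_0$ be the integer part of the right side. We have shown that $\nabla^2U$ has at least
$N-m_0$ negative eigenvalues everywhere. This property, positivity and decay at infinity persist
under small perturbations in the strong $C^2$ topology, in which Morse functions are dense. So they
hold for some Morse function $\widetilde U$. Then $-\log\widetilde U$ is a Morse function with
compact sublevel sets, all of whose indices are at most $m_0$. The result follows from
\cite[Theorem 3.5]{Mi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
For $\mathbb O$, Theorem \ref{thm:gap} allows us to take $s<16$ in Proposition \ref{prop:Morse}.
Then $\frac23(s+2)<12$.

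For $\mathbb H$ and $n\geq14$, we have
\[
 (3n-2)(n-4)(\Lambda-12n-9)=4n^3-59n^2+70n-72>0 .
\]
Indeed, the cubic equals $320$ at $n=14$, and $4n>59$ for $n\geq15$. Put $s_0=4n-1-3/n$. Then
$s_0>h/2$ and
\[
 s_0(h-s_0)=12n+9-\frac{12}n-\frac9{n^2}<\Lambda .
\]
So $\delta<s_0$ by Theorem \ref{thm:gap} and \eqref{eq:EPS}. We may therefore take $s<s_0$ in
Proposition \ref{prop:Morse}, and $\frac n{n+1}(s+2)<\frac n{n+1}(s_0+2)=4n-3$.
\end{proof}

\appendix

\section{The ground state of a hyperplane}

Let $\Gamma$ preserve a totally geodesic $\mathbb F$-hyperplane of $X$ and act cocompactly on it.
Then $M$ has infinite volume and injectivity radius bounded below. It retracts onto a closed
manifold of dimension $N-d$, so the bound $4n-4$ in Theorem \ref{thm:dim} is sharp.

Let $r$ be the distance to the hyperplane, $t=\tanh^2r$, $s=N-2$ and $u=\cosh^{-s}r$. The Hessian
of $r$ equals $2\coth2r$ on $\ell(v)\cap v^\perp$ and $\tanh r$ on $\ell(v)^\perp$. Hence $y=w=0$
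and
\[
 \rho=s^2t,\qquad\alpha=s(1-t),\qquad\gamma=(d-1)s(1+t),\qquad\Delta u=-ds\,u .
\]
The measure $u^2dV$ is finite. After normalization, $t$ has the beta distribution with parameters
$d/2$ and $(N-d-2)/2$. So $\lambda_0(M)=ds$, $\delta=s$, and
\[
 \E[t]=\frac ds,\qquad\E[t^2]=\frac{d(d+2)}{s(s+2)} .
\]
From these moments we obtain
\begin{align*}
 \E[k\gamma^2-\gamma z]&=(d-1)s^2\,\E\big[(1+t)((s+2)t-d)\big]=4(d-1)\lambda,\\
 \frac n{n-1}\E\big[(\gamma+z-\lambda')^2\big]&=n(n-1)d^2s^2\,\E\Big[\Big(t-\frac1n\Big)^2\Big]
  =\frac{n-1}n\lambda\mu ,
\end{align*}
since $\mu=2d(n-1)$. Thus \eqref{eq:C} and \eqref{eq:L} are equalities for this group. It also
shows that $\Lambda$ in Theorem \ref{thm:gap} cannot be replaced by a number larger than $16n-8$
for $\mathbb H$, or $112$ for $\mathbb O$.

\end{document}
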